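\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf u}
\newcommand{\vm}{\mathbf m}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bphi}{\boldsymbol\varphi}
\newcommand{\mt}{\mathbb T^N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
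\newcommand{\cE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\ds}{\,\mathrm dt'}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Compressible fluids with arbitrarily weak transport noise]
{Global well-posedness of the compressible Navier--Stokes system with arbitrarily weak transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic Navier--Stokes system on the torus with a Stratonovich transport noise of Kraichnan type acting on density and momentum. The noise has a small H\"older exponent, and its intensity is an arbitrary positive number. We prove that for initial data of any size, with density bounded above and below, there is a unique global solution, and that with probability one it neither implodes nor develops vacuum. The noise does not depend on the data. In two dimensions the result holds for all physical viscosities and all adiabatic exponents $\gamma\ge1$. In three dimensions it holds for $\lambda<7\mu$ and $1\le\gamma\le5/3$. This range contains parameters for which smooth solutions of the deterministic system blow up.
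\end{abstract}

\subjclass[2020]{60H15, 60H50, 35R60, 76N10, 35Q30}
\keywords{Compressible fluids, stochastic Navier--Stokes system, transport noise, Kraichnan model, regularization by noise}

\maketitle

\section{Introduction}

Smooth solutions of the three-dimensional compressible Navier--Stokes system can implode, meaning that the density becomes infinite in finite time \cite{MRRS,BCG,CGSS}. Global weak solutions exist by the theory of Lions and Feireisl \cite{Li,FNP}, but that theory gives neither uniqueness nor a pointwise bound on the density. One may ask whether a random perturbation which respects the conservation laws can repair these defects.

With this motivation, Breit, Feireisl, Hofmanov\'a and Zatorska \cite{BFHZ} introduced a model in which a solenoidal random field is added to the velocity that transports mass and momentum. For the density $\vr$ and the velocity $\vu$ it reads
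\begin{align}
\dd\vr+\Div(\vr\vu)\dt&=\sum_k\Div(\vr\bQ_k)\circ\dd W_k,\label{p1}\\
\dd(\vr\vu)+\Div(\vr\vu\otimes\vu)\dt+\nabla p(\vr)\dt&=\Div\mathbb S(\nabla\vu)\dt+\sum_k\Div(\vr\vu\otimes\bQ_k)\circ\dd W_k.\label{p2}
\end{align}
The $W_k$ are independent Wiener processes and the $\bQ_k$ are given vector fields with $\Div\bQ_k=0$. The fluid occupies the torus $\mt$, $N=2,3$, and the constitutive relations are
\begin{equation}\label{const}
\mathbb S(\nabla\vu)=\mu(\nabla\vu+\nabla\vu^T)+\lambda\Div\vu\,\mathbb I,\qquad p(\vr)=a\vr^\gamma,
\end{equation}
with $\mu>0$, $\mu+\lambda\ge0$, $a>0$ and $\gamma\ge1$. We write $\vm=\vr\vu$ and
\[
\cL\vu=\Div\mathbb S(\nabla\vu)=\mu\Delta\vu+(\mu+\lambda)\nabla\Div\vu .
\]

Weak martingale solutions were constructed in \cite{BFHZ} for constant fields $\bQ_k$, and by Breit, Feireisl, Hofmanov\'a and Mucha \cite{BFHM} for smooth fields depending on $x$. These works leave open whether the noise improves anything. For constant fields it does not, because a random translation turns \eqref{p1}--\eqref{p2} into the deterministic system.

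We show that well-posedness is restored if the $\bQ_k$ generate a Kraichnan field with a small H\"older exponent. The precise statement is Theorem \ref{thm:main}. Its main features are the following.
\begin{itemize}
\item[(i)] The noise is fixed once and for all, and its intensity may be arbitrarily small.
\item[(ii)] The initial data may be arbitrarily large and discontinuous. The solution exists for all times with probability one, and on each bounded time interval its density is bounded above and away from zero.
\item[(iii)] The solution is strong in the probabilistic sense, it is pathwise unique, and it depends continuously on the data.
\end{itemize}
For $N=2$ nothing beyond \eqref{const} is assumed. For $N=3$ it suffices that $\lambda<7\mu$ and $\gamma\le5/3$. This covers the adiabatic exponents of all ideal gases, the isothermal case, and Stokes' relation $3\lambda+2\mu=0$.

Section \ref{s:noise} describes the noise and states the theorem. Section \ref{s:lin} treats the linear transport equation with a source. In Section \ref{s:smooth} we solve an approximate system with smooth noise and derive uniform bounds. Section \ref{s:rough} contains the stability estimate and the passage to the limit.

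\subsection{Energy estimates}
We first describe the mechanism formally. Solenoidal transport does not change integrals of functions of $(\vr,\vm)$. Hence the noise is absent from the energy balance, and also from the balance of the higher moments $\int\vr|\vu|^q\dx$. Let $R$ be the maximum of the density on $[0,T]\times\mt$. From these two balances we deduce
\begin{equation}\label{idea1}
\sup_{t\le T}\|\vm\|_{L^{q_1}}\le CR^{1-c}\qquad\text{for some }q_1>N,\ c>0.
\end{equation}
This estimate also holds without noise, and it does not exclude implosion.

The noise enters through the continuity equation, which we regard as a linear equation for $\vr$ with source $\Div\vm$. We prove that it obeys the same maximum estimate as the heat equation,
\begin{equation}\label{idea2}
R\le\|\vr_0\|_{L^\infty}+C(\omega)\sup_{t\le T}\|\vm\|_{L^{q_1}},
\end{equation}
in a suitable probabilistic sense. Since \eqref{idea1} is sublinear in $R$, the two inequalities bound $R$, however large $C(\omega)$ may be. This is why no condition on the intensity appears.

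To prove \eqref{idea2} we replace the modes of frequency larger than $M$ by their eddy diffusivity, which is of order $M^{-2\alpha}$ if the noise has H\"older exponent $\alpha$. The resulting equation is parabolic and satisfies a pathwise De Giorgi estimate, with a loss $M^{2\alpha}$. Passing from $M$ to $2M$ changes the solution in $L^2$ by a negative power of $M$ which does not depend on $\alpha$. For small $\alpha$ this gain outweighs the loss, and we can sum over dyadic $M$.

\subsection{Comparison with earlier work}
For the \emph{incompressible} Navier--Stokes equations, Flandoli and Luo \cite{FL} showed that a transport noise in the vorticity equation suppresses blow-up with high probability. Agresti \cite{Ag} recently obtained global smooth solutions with high probability for transport noise in the velocity equation. In both results the noise is chosen in terms of the size of the data and of the prescribed probability. We are not aware of a published result giving global well-posedness of \eqref{p1}--\eqref{p2} for large data. Our argument uses compressibility in an essential way and says nothing about the incompressible system.

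Coghi and Maurelli \cite{CM} discovered that the rough noise of Kraichnan \cite{Kr} is coercive in negative Sobolev norms, and used this to prove uniqueness for the two-dimensional Euler equations. The effect was developed further in \cite{BGM,GGM,DGP} and, on the torus, in \cite{LTZ,Ro,LT}. Lemmas \ref{L:balance} and \ref{L:weights} and the basic form of Proposition \ref{P:neg} are versions of these results. We give a short proof adapted to small $\alpha$. The Fourier identity behind them, and the principle that high modes act as a Laplacian, go back to Galeati \cite{Ga}. Comparing consecutive scales, each with its own eddy diffusivity, is in the spirit of Armstrong and Vicol \cite{AV}.

On the deterministic side, the balance of $\int\vr|\vu|^q\dx$ under a restriction on $\lambda/\mu$ goes back to Hoff \cite{Ho}. The condition $\lambda<7\mu$ is the one under which Sun, Wang and Zhang \cite{SWZ} proved that a bound on the density prevents blow-up. Diffusion of mass is a feature of Brenner's model, see \cite{FV}. Velocity moments were combined with a parabolic equation for the density in the work of Huang, Meng and Zhang \cite{HMZ} on the Navier--Stokes--Korteweg system. Finally, we estimate differences of momenta in $H^{-1}$, as is classical for nonlinear diffusion equations \cite{Bz}.

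\section{Kraichnan noise}\label{s:noise}

We take $\mt=(\R/2\pi\Z)^N$ with normalized Lebesgue measure and put
\[
\widehat Y(\xi)=\int_{\mt}Ye^{-i\xi\cdot x}\dx,\qquad
\|Y\|_{H^s}^2=|\widehat Y(0)|^2+\sum_{\xi\ne0}|\xi|^{2s}|\widehat Y(\xi)|^2 .
\]

\subsection{The noise and its It\^o form}
Fix an exponent $\alpha\in(0,1/8]$ and an intensity $\nu>0$. For $l\in\Z^N\setminus\{0\}$ let
\[
\theta_l^2=\nu|l|^{-N-2\alpha},
\]
and let $\Pi_l$ be the orthogonal projection onto $l^\perp$. From each pair $\{l,-l\}$ select one element, and let $e$ run through an orthonormal basis of $l^\perp$. We enumerate the solenoidal fields
\[
\sqrt2\,\theta_l\,e\cos(l\cdot x),\qquad \sqrt2\,\theta_l\,e\sin(l\cdot x)
\]
as $(\bQ_k)_{k\ge1}$ and denote the frequency of $\bQ_k$ by $l_k$. The $W_k$ are independent Wiener processes on a given stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ with a complete right-continuous filtration. The Gaussian field $\sum_k\bQ_k(x)W_k(t)$ is H\"older continuous in $x$ of every order less than $\alpha$.

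By the symmetries of the lattice, for $M\ge0$,
\begin{equation}\label{cov}
\sum_{|l_k|>M}\bQ_k\otimes\bQ_k=\sum_{|l|>M}\theta_l^2\Pi_l=2\kappa_M\mathbb I,\qquad
\kappa_M=\frac{N-1}{2N}\sum_{|l|>M}\theta_l^2 .
\end{equation}
We set $\kappa=\kappa_0$ and $\kappa_\infty=0$. Summation over dyadic shells gives
\begin{equation}\label{kappa}
c_N\,\nu\alpha^{-1}M^{-2\alpha}\le\kappa_M\le C_N\,\nu\alpha^{-1}M^{-2\alpha},\qquad M\ge1,
\end{equation}
with positive constants depending only on $N$.

As in \cite{BFHZ}, the Stratonovich integrals are defined through their It\^o correction. By \eqref{cov} the correction is $\kappa\Delta$. Thus \eqref{p1}--\eqref{p2} is, by definition, the case $M=\infty$ of the system
\begin{equation}\label{EM}
\begin{aligned}
\dd\vr+\Div\vm\dt&=\kappa\Delta\vr\dt+\sum_{|l_k|\le M}\bQ_k\cdot\nabla\vr\,\dd W_k,\\
\dd\vm+\Div(\vm\otimes\vu)\dt+\nabla p(\vr)\dt&=\cL\vu\dt+\kappa\Delta\vm\dt+\sum_{|l_k|\le M}\bQ_k\cdot\nabla\vm\,\dd W_k.
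\end{aligned}
\end{equation}
For finite $M$, this is the Stratonovich system driven by the modes $|l_k|\le M$, with the artificial viscosity $\kappa_M\Delta$ in both equations. For $M=\infty$ no such viscosity is left.

\subsection{Solutions and main result}
Fix $q\in(N,4]$ and define
\[
\NN(\vr,\vm)=\|\vr\|_{L^\infty}+\|1/\vr\|_{L^\infty}+\|\vm\|_{L^q},
\]
with $\NN=\infty$ unless $\vr>0$ a.e. The sublevel sets of $\NN$ are weakly compact in $L^2$. The energy is
\[
\cE(\vr,\vm)=\int_{\mt}\Big(\frac{|\vm|^2}{2\vr}+P(\vr)\Big)\dx,
\]
where $P(\vr)=\frac a{\gamma-1}\vr^\gamma$ if $\gamma>1$ and $P(\vr)=a\vr\log\vr$ if $\gamma=1$.

\begin{Definition}\label{D:sol}
Let $1\le M\le\infty$, and let $(\vr_0,\vm_0)$ be deterministic with $\NN(\vr_0,\vm_0)<\infty$. An adapted process $(\vr,\vm)$ with weakly continuous paths in $L^2(\mt)$ is a \emph{solution} of \eqref{EM} if the following holds, with $\vu=\vm/\vr$.
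\begin{itemize}
\item Almost surely, $\sup_{t\le T}\NN(\vr(t),\vm(t))<\infty$ for all $T>0$.
\item For every $\psi\in C^\infty(\mt)$, almost surely for all $t\ge0$,
\[
\int_{\mt}(\vr(t)-\vr_0)\psi\dx=\int_0^t\!\!\int_{\mt}(\vm\cdot\nabla\psi+\kappa\vr\Delta\psi)\dx\ds-\sum_{|l_k|\le M}\int_0^t\!\!\int_{\mt}\vr\,\bQ_k\cdot\nabla\psi\dx\,\dd W_k .
\]
\item For every $\bphi\in C^\infty(\mt;\R^N)$, almost surely for all $t\ge0$,
\begin{align*}
\int_{\mt}(\vm(t)-\vm_0)\cdot\bphi\dx&=\int_0^t\!\!\int_{\mt}\big(\vm\otimes\vu:\nabla\bphi+p(\vr)\Div\bphi+\vu\cdot\cL\bphi+\kappa\vm\cdot\Delta\bphi\big)\dx\ds\\
&\quad-\sum_{|l_k|\le M}\int_0^t\!\!\int_{\mt}\vm\cdot(\bQ_k\cdot\nabla)\bphi\dx\,\dd W_k .
\end{align*}
\end{itemize}
\end{Definition}

The series of stochastic integrals converge because $\sum_l\theta_l^2<\infty$.

\begin{Theorem}\label{thm:main}
Let $N\in\{2,3\}$ and assume \eqref{const}. Let $q\in(N,4]$ satisfy
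\begin{equation}\label{hyp}
(\mu+\lambda)(q-2)^2<4\mu(q-1),\qquad\text{and}\qquad\gamma<3-\frac4q\quad\text{if }N=3 .
\end{equation}
There is $\alpha_0=\alpha_0(N,q,\gamma)>0$ such that the following holds for every $\alpha\in(0,\alpha_0]$ and every $\nu>0$.
\begin{itemize}
\item[(a)] For all data with
\[
\vr_0>0,\qquad\vr_0,\ 1/\vr_0\in L^\infty(\mt),\qquad\vm_0\in L^q(\mt;\R^N),
\]
the system \eqref{p1}--\eqref{p2} has a global solution in the sense of Definition \ref{D:sol}. Any two solutions with the same data are indistinguishable.
\item[(b)] Almost surely, for all $T>0$, we have $\vu\in L^2(0,T;H^1)$, $\vr\in L^2(0,T;H^{3/4})$ and
\begin{equation}\label{ene}
\cE(\vr(T),\vm(T))+\int_0^T\!\!\int_{\mt}\mathbb S(\nabla\vu):\nabla\vu\dx\dt\le\cE(\vr_0,\vm_0).
\end{equation}
\item[(c)] If a sequence of data is bounded with respect to $\NN$ and converges weakly in $L^2$ to $(\vr_0,\vm_0)$, then the solutions converge to $(\vr,\vm)$ in probability in $L^2((0,T)\times\mt)$ for every $T>0$.
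\end{itemize}
\end{Theorem}

\begin{Remark}
For $N=2$, condition \eqref{hyp} holds for all $q$ close to $2$. For $N=3$ it holds for all $q$ close to $3$ if $\lambda<7\mu$ and $\gamma\le5/3$. It holds with $q=4$ if $\lambda<2\mu$ and $\gamma<2$.
\end{Remark}

\begin{Remark}
The parameters $N=3$, $\mu=1$, $\lambda=-1$, $\gamma=7/5$ are admissible. For them, \cite{CGSS} provides smooth periodic data with positive density whose deterministic evolution implodes. By Theorem \ref{thm:main} the same data produce, for every $\nu>0$, a global solution whose density is almost surely bounded on bounded time intervals.
\end{Remark}

\begin{Remark}
The exponent $\alpha_0$ is small, and we have not tried to optimize it. The theorem does not cover smooth noise, initial vacuum, or three-dimensional fluids with $\lambda\ge7\mu$ or $\gamma\ge2$. Uniqueness is asserted within the class of Definition \ref{D:sol}, which requires neither an energy inequality nor derivatives of $\vr$ and $\vu$.
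\end{Remark}

From now on we fix $T>0$ and set
\begin{equation}\label{sigma0}
\sigma_0=\frac14\Big(1-\frac Nq\Big)\in\Big(0,\frac18\Big].
\end{equation}
Unless stated otherwise, constants $C$ may depend on $T$, $\alpha$, $\nu$, the exponents and the coefficients in \eqref{const}. They never depend on the cut-off $M$.

\section{The linear equation}\label{s:lin}

\subsection{Negative Sobolev norms}
Let $1\le M\le M'\le\infty$ and let $\tau\le T$ be a stopping time. We consider scalar or vector-valued processes satisfying
\begin{equation}\label{lin}
\dd Y=(\kappa\Delta Y+f)\dt+\sum_{|l_k|\le M}\bQ_k\cdot\nabla Y\,\dd W_k+\sum_{M<|l_k|\le M'}\bQ_k\cdot\nabla Y'\,\dd W_k
\end{equation}
on $[0,\tau]$ in the sense of distributions. Here $Y(0)\in L^2$ is deterministic, all processes are progressively measurable, and
\[
\E\int_0^\tau\big(\|Y\|_{L^2}^2+\|Y'\|_{L^2}^2+\|f\|_{H^{-2}}^2\big)\dt<\infty .
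\]
Differences of solutions with cut-offs $M'$ and $M$ satisfy an equation of this form.

Put $\Gamma(\xi,l)=\theta_l^2|\Pi_l\xi|^2$. Since $\Pi_l\xi=\Pi_l(\xi+l)$, we have
\begin{equation}\label{Gamma}
\Gamma(\xi+l,l)=\Gamma(\xi,l)\le\theta_l^2\min\{|\xi|^2,|\xi+l|^2\},\qquad\sum_l\Gamma(\xi,l)=2\kappa|\xi|^2 .
\end{equation}
A \emph{weight} is a family $w(\xi)$, $\xi\in\Z^N$, of nonnegative numbers or nonnegative symmetric matrices, with $w(0)=0$ and $\sup_\xi|\xi|^2|w(\xi)|<\infty$. We write $w[z]=\bar z\cdot wz$ and
\[
\cA w(\xi)=\sum_l\Gamma(\xi,l)\big(w(\xi+l)-w(\xi)\big),\qquad
\mathcal Bw(\xi)=\sum_{M<|l|\le M'}\Gamma(\xi,l)\,w(\xi+l).
\]

\begin{Lemma}\label{L:balance}
For every weight $w$ and $t\le T$,
\[
\E\sum_\xi w[\widehat Y(t\wedge\tau)]\le\sum_\xi w[\widehat Y(0)]+\E\int_0^{t\wedge\tau}\sum_\xi\Big(\cA w[\widehat Y]+2\operatorname{Re}\overline{\widehat Y}\cdot w\widehat f+\mathcal Bw[\widehat{Y'}]\Big)\ds ,
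\]
where all weights and Fourier coefficients are evaluated at $\xi$.
\end{Lemma}

\begin{proof}
For the two fields associated with $l$ and $e$, the Fourier coefficients of $\bQ_k\cdot\nabla Y$ at $\xi$ are
\[
\frac{i\theta_l(e\cdot\xi)}{\sqrt2}\big(\widehat Y(\xi-l)+\widehat Y(\xi+l)\big),\qquad
\frac{\theta_l(e\cdot\xi)}{\sqrt2}\big(\widehat Y(\xi-l)-\widehat Y(\xi+l)\big).
\]
By the parallelogram law, the second order term in It\^o's formula for $w(\xi)[\widehat Y(\xi)]$ equals
\[
\sum_{|l|\le M}\Gamma(\xi,l)\,w(\xi)[\widehat Y(\xi-l)]+\sum_{M<|l|\le M'}\Gamma(\xi,l)\,w(\xi)[\widehat{Y'}(\xi-l)].
\]
The Laplacian contributes $-2\kappa|\xi|^2w(\xi)[\widehat Y(\xi)]$. The martingale term has mean zero, because $\widehat Y(\xi)$ is a square integrable semimartingale. We sum over $\xi$ and shift $\xi$ by $l$. All series converge absolutely, since $\Gamma(\xi,l)|w(\xi+l)|\le C\theta_l^2$ by \eqref{Gamma}. Adding the nonnegative terms $\Gamma(\xi,l)w(\xi+l)[\widehat Y(\xi)]$ with $|l|>M$ gives the claim.
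\end{proof}

\begin{Lemma}\label{L:weights}
\textup{(a)} There is $\alpha_1=\alpha_1(N,\sigma_0)\in(0,\sigma_0]$ such that for $\alpha\le\alpha_1$, $\sigma\in[\sigma_0,3/4]$ and $K\ge1$ the weight $w(\xi)=|\xi|^{-2\sigma}(1+|\xi|^2/K^2)^{\sigma-1}$ satisfies
\[
\cA w(\xi)\le-\nu|\xi|^{2-2\alpha}w(\xi),\qquad\xi\neq0.
\]
\textup{(b)} The weight $w(\xi)=\big(\mu|\xi|^2\mathbb I+(\mu+\lambda)\xi\otimes\xi\big)^{-1}$ satisfies $\cA w(\xi)\le C|\xi|^{-2\alpha}\mathbb I$ for $\xi\ne0$.
\end{Lemma}

\begin{proof}
(a) The function $w$ is radial, $|\xi|^{2\sigma}w$ is nonincreasing in $|\xi|$, and $|\xi|^2w$ is nondecreasing. Moreover $|\nabla^2w|\le C_N|\xi|^{-2}w(\xi)$ on the ball of radius $|\xi|/2$ around $\xi$. In this proof $C_N$ depends only on $N$. We split the sum defining $\cA w$ into three parts.

For $|l|\le|\xi|/2$ we pair $l$ with $-l$ and use Taylor's formula. This part is at most
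\[
C_N\nu\,w(\xi)\sum_{|l|\le|\xi|/2}|l|^{2-N-2\alpha}\le C_N\nu|\xi|^{2-2\alpha}w(\xi).
\]
For $|\xi|/2<|l|\le4|\xi|$, monotonicity and \eqref{Gamma} give
\[
\Gamma(\xi,l)w(\xi+l)\le\theta_l^2|\xi+l|^2w(\xi+l)\le25\,\theta_l^2|\xi|^2w(\xi).
\]
So this part is also at most $C_N\nu|\xi|^{2-2\alpha}w(\xi)$.

For $|l|>4|\xi|$ we have $w(\xi+l)\le3^{-2\sigma_0}w(\xi)$. By \eqref{cov} and \eqref{kappa} the last part is at most
\[
-2(1-3^{-2\sigma_0})\kappa_{4|\xi|}|\xi|^2w(\xi)\le-c_N(1-3^{-2\sigma_0})\alpha^{-1}\nu|\xi|^{2-2\alpha}w(\xi).
\]
It dominates the other two when $\alpha$ is small.

(b) The weight is smooth away from the origin and homogeneous of degree $-2$. The part $|l|\le|\xi|/2$ is bounded by $C|\xi|^{-2\alpha}$ as above. In the remaining part we drop the negative term and use $\Gamma(\xi,l)|w(\xi+l)|\le C\theta_l^2$ together with \eqref{kappa}.
\end{proof}

We assume $\alpha\le\alpha_1$ in the rest of the paper.

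\begin{Proposition}\label{P:neg}
Let $Y$ be a scalar solution of \eqref{lin} with $f=-\Div\bG$, and let $\sigma\in[\sigma_0,3/4]$. Then for $t\le T$
\[
\E\|Y(t\wedge\tau)\|_{H^{-\sigma}}^2+\E\int_0^{t\wedge\tau}\|Y\|_{H^{1-\alpha-\sigma}}^2\ds\le C\|Y(0)\|_{H^{-\sigma}}^2+C\,\E\int_0^{t\wedge\tau}\big(\|\bG\|_{L^2}^2+\mathcal R\big)\ds,
\]
where $\mathcal R=\kappa_M\|Y'\|_{H^{1-\sigma}}^2$. If $\sigma=3/4$ one may take $\mathcal R=M^{-1/2}\|Y'\|_{H^{1/2}}^2$ instead. If $M=M'$ one may take $\mathcal R=0$.
\end{Proposition}

\begin{proof}
The mean of $Y$ is constant in time. For the other modes we apply Lemma \ref{L:balance} with the weight of Lemma \ref{L:weights}(a). Since $\alpha\le\sigma$, we have $|\xi|^{2\alpha}w\le1$, and so
\[
2w|\xi||\widehat\bG||\widehat Y|\le\frac\nu2|\xi|^{2-2\alpha}w|\widehat Y|^2+\frac2\nu|\widehat\bG|^2 .
\]
The first term on the right is summable and is absorbed by $\cA w$.

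By \eqref{Gamma}, $\Gamma(\xi,l)w(\xi+l)\le\theta_l^2|\xi|^{2-2\sigma}$, whence $\mathcal Bw(\xi)\le C\kappa_M|\xi|^{2-2\sigma}$. Now let $\sigma=3/4$. The quantity $|\Pi_l\xi|^2|\xi+l|^{-3/2}$ is at most $|\xi|^{1/2}$, and it is also at most $|\xi||\xi+l|^{-1/2}$. We use the first bound if $|l|\le2|\xi|$ and the second otherwise. In both cases we get $\sqrt2\,|\xi||l|^{-1/2}$, so that $\mathcal Bw(\xi)\le CM^{-1/2}|\xi|$. If $M=M'$ then $\mathcal Bw=0$. It remains to let $K\to\infty$ by monotone convergence.
\end{proof}

\subsection{The maximum estimate}
Let $M<\infty$ and let $\bG\in L^2(\Omega\times(0,T)\times\mt)$ be progressively measurable. By \eqref{cov} the scalar equation
\begin{equation}\label{V}
\dd V+\Div\bG\dt=\kappa\Delta V\dt+\sum_{|l_k|\le M}\bQ_k\cdot\nabla V\,\dd W_k
\end{equation}
is strictly parabolic. For $V(0)\in L^2$ it has a unique solution in $L^2(\Omega;C([0,T];L^2)\cap L^2(0,T;H^1))$, see \cite{KR}.

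Let $z\ge\esssup V(0)$. We apply It\^o's formula \cite{Kry} to smooth approximations of $\int(V-z)_+^2\dx$. The stochastic integrals vanish because $\Div\bQ_k=0$, and the second order term cancels $(\kappa-\kappa_M)\Delta$. Hence
\begin{equation}\label{trunc}
\frac12\|(V(t)-z)_+\|_{L^2}^2+\kappa_M\int_0^t\|\nabla(V-z)_+\|_{L^2}^2\ds=\int_0^t\!\!\int_{\mt}\bG\cdot\nabla(V-z)_+\dx\ds .
\end{equation}
By continuity in $z$, this holds outside one null set for all $t$ and $z$. In particular, $V\le\esssup V(0)$ if $\bG=0$.

In the rest of this section $s\in(2,\infty]$ and $r\in(N,\infty)$ satisfy
\begin{equation}\label{sub}
\frac2s+\frac Nr<1 .
\end{equation}
We abbreviate $L^s(0,T;L^r(\mt))$ by $L^sL^r$, and write $|A|$ for the measure of $A\subset(0,T)\times\mt$.

\begin{Lemma}\label{L:DG}
There is $\vartheta=\vartheta(N,s,r)\in(0,1)$ such that the solution of \eqref{V} with $V(0)=0$ satisfies, almost surely for all $z\ge0$,
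\[
\esssup_{(0,T)\times\mt}V\le z+C\kappa_M^{-1}\|\bG\|_{L^sL^r}\,|\{V>z\}|^{\vartheta}.
\]
\end{Lemma}

\begin{proof}
Define $s_1,r_1\in[2,\infty)$ by $1/s_1=1/2-1/s$ and $1/r_1=1/2-1/r$, and put
\[
b(z)=\|\one_{\{V>z\}}\|_{L^{s_1}L^{r_1}} .
\]
By \eqref{trunc} and the inequalities of Young and H\"older,
\[
\|(V-z)_+\|_{L^\infty L^2}+\|\nabla(V-z)_+\|_{L^2L^2}\le C\kappa_M^{-1}\|\bG\|_{L^sL^r}\,b(z).
\]
By \eqref{sub} there is $\chi>1$ with $\frac2{\chi s_1}+\frac N{\chi r_1}=\frac N2$. Since $\chi s_1>2$, the Gagliardo--Nirenberg inequality shows that the left-hand side controls $\|(V-z)_+\|_{L^{\chi s_1}L^{\chi r_1}}$. Therefore
\[
(z'-z)\,b(z')^{1/\chi}\le C\kappa_M^{-1}\|\bG\|_{L^sL^r}\,b(z),\qquad z'>z\ge0 .
\]
Stampacchia's lemma \cite[Lemma II.B.1]{KS} states that a nonincreasing function $b\ge0$ with $b(z')\le(A\,b(z)/(z'-z))^\chi$ for all $z'>z\ge z_0$ vanishes at $z_0+2^{\chi/(\chi-1)}A\,b(z_0)^{1-1/\chi}$. Finally, $b(z)\le C|\{V>z\}|^{1/\max\{s_1,r_1\}}$.
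\end{proof}

The next result is the rigorous form of \eqref{idea2}. Its constant stays bounded although $\kappa_M\to0$.

\begin{Proposition}\label{P:max}
Assume \eqref{sub} and let $\beta\in[1,\infty)$. There is $\alpha_2=\alpha_2(N,s,r,\beta)>0$ with the following property. Let $\alpha\le\min\{\alpha_1,\alpha_2\}$, and let $\bG$ be progressively measurable with $\|\bG\|_{L^sL^r}\le K$ almost surely for a constant $K$. Let $V_n$ solve \eqref{V} with $M=2^n$ and $V_n(0)=0$. Then
\[
\E\sup_{n\ge0}\|V_n\|_{L^\infty((0,T)\times\mt)}^\beta\le CK^\beta .
\]
\end{Proposition}

\begin{proof}
We may assume $K=1$ and $\beta\vartheta\ge1$. Proposition \ref{P:neg} with $\sigma=1/4$ and $M=M'$ gives
\[
\E\int_0^T\|V_n\|_{H^{1/2}}^2\dt\le C .
\]
The difference $Y=V_{n+1}-V_n$ solves \eqref{lin} with $M=2^n$, $M'=2^{n+1}$, $Y'=V_{n+1}$, $f=0$ and $Y(0)=0$. Proposition \ref{P:neg} with $\sigma=3/4$ therefore yields
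\[
\E\|V_{n+1}-V_n\|_{L^2L^2}^2\le C2^{-n/2}.
\]
By Chebyshev's inequality, the sets $A_n=\{|V_{n+1}-V_n|>2^{-n/8}\}$ satisfy $\E|A_n|\le C2^{-n/4}$.

Let $z_n=\esssup(V_n)_+$. Lemma \ref{L:DG} with $z=0$ gives $z_0\le C$. Up to a null set, $\{V_{n+1}>z_n+2^{-n/8}\}$ is contained in $A_n$. So Lemma \ref{L:DG} and \eqref{kappa} imply
\[
z_{n+1}\le z_n+2^{-n/8}+C2^{2\alpha n}|A_n|^\vartheta .
\]
Since $|A_n|\le T$ and $\beta\vartheta\ge1$, we have $\E|A_n|^{\beta\vartheta}\le C2^{-n/4}$. Minkowski's inequality gives
\[
\big\|\sup_nz_n\big\|_{L^\beta(\Omega)}\le C+C\sum_{n\ge0}2^{2\alpha n-n/(4\beta)},
\]
which is finite if $\alpha\le\alpha_2:=1/(16\beta)$. The same argument applies to $-V_n$.
\end{proof}

\section{Smooth noise}\label{s:smooth}

In this section $M=2^n$ is finite and the data are smooth, with
\[
\NN(\vr_0,\vm_0)\le\Lambda_0 .
\]
Constants may now depend on $\Lambda_0$, but on no other information about the data. We call a solution \emph{classical} if $\vr>0$ and all spatial derivatives of $\vr$ and $\vu$ are continuous in $(t,x)$.

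\begin{Proposition}\label{P:smooth}
Assume \eqref{hyp}. There is $\alpha_0(N,q,\gamma)\in(0,\alpha_1]$ such that for $\alpha\le\alpha_0$ the system \eqref{EM} has a global classical solution. It satisfies \eqref{ene} and
\begin{equation}\label{tight}
\PP\Big(\sup_{t\le T}\NN(\vr(t),\vm(t))>\Lambda\Big)\le\pi(\Lambda),\qquad\lim_{\Lambda\to\infty}\pi(\Lambda)=0,
\end{equation}
where the function $\pi$ depends on the data only through $\Lambda_0$ and is independent of $n$.
\end{Proposition}

\subsection{The approximate solutions}
Let $X_t$ be the flow of
\[
\dd X_t=-\sum_{|l_k|\le M}\bQ_k(X_t)\circ\dd W_k,\qquad X_0=\mathrm{id}.
\]
It consists of smooth volume preserving diffeomorphisms whose spatial derivatives are locally H\"older continuous in time \cite{Ku}. Put $B=(\nabla X_t)^{-1}$. In the variable $y=X_t^{-1}(x)$, the derivative $\partial_{x_i}$ becomes
\[
D_i=\sum_jB_{ji}\partial_{y_j}=\sum_j\partial_{y_j}(B_{ji}\,\cdot\,).
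\]
By the It\^o--Wentzell formula, the classical solutions of \eqref{EM} correspond to those of
\begin{equation}\label{flow}
\begin{aligned}
\partial_t\vr&=\kappa_MD\cdot D\vr-D\cdot(\vr\vu),\\
\partial_t\vu&=\vr^{-1}\cL_D\vu+\kappa_MD\cdot D\vu+\big(2\kappa_M\vr^{-1}D\vr-\vu\big)\cdot D\vu-\vr^{-1}Dp(\vr),
\end{aligned}
\end{equation}
where $\cL_D$ is $\cL$ with $\nabla$ replaced by $D$. For fixed $\omega$ this is a deterministic quasilinear system. Its principal part is block diagonal and strongly elliptic.

We use three standard facts, with the corresponding estimates. They concern linear parabolic systems on a bounded time interval, with smooth initial data and H\"older continuous, strongly elliptic leading coefficients. Let $1<s<\infty$.
\begin{itemize}
\item[(P1)] A right-hand side in $L^sL^q$ gives a solution in $W^{1,s}L^q\cap L^sW^{2,q}$. In divergence form, a right-hand side $\Div F$ with $F\in L^sL^q$ gives a solution in $L^sW^{1,q}$. See \cite{DK}.
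\item[(P2)] A bounded solution of a scalar equation in divergence form, with right-hand side $\Div F$, $F\in L^sL^q$ and $2/s+N/q<1$, is H\"older continuous. See \cite[Chapter III]{LSU}.
\item[(P3)] If all coefficients and the right-hand side are H\"older continuous, the solution belongs to a parabolic H\"older space $C^{1+\epsilon/2,2+\epsilon}$. See \cite[Chapters IV and VII]{LSU}.
\end{itemize}

\begin{Lemma}\label{L:local}
There is a unique adapted classical solution of \eqref{EM} on a maximal interval $[0,T_*)$, where $T_*>0$ is a stopping time. If $T_*<\infty$, then $\sup_{t<T_*}\NN(\vr(t),\vm(t))=\infty$.
\end{Lemma}

\begin{proof}
Fix $\omega$. The usual contraction argument based on (P3) gives a unique local solution of \eqref{flow}. It can be continued as long as $\vr$ stays away from zero and $(\vr,\vu)$ stays bounded in some $C^{2+\epsilon}(\mt)$. Differentiating the equations shows that it is smooth in $y$. The solution up to time $t$ depends continuously on $B|_{[0,t]}$, which gives adaptedness.

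Suppose that $T_*<\infty$ and that $\NN$ is bounded on $[0,T_*)$. In this paragraph the bounds may depend on $\omega$ and $M$. Choose $s<\infty$ with $2/s+N/q<1$. The first equation of \eqref{flow} has the source $-\Div(B\vm)$ with $B\vm\in L^\infty L^q$. By (P1) and (P2), $\nabla\vr\in L^sL^q$ and $\vr$ is H\"older continuous up to $T_*$. We now view the second equation as a linear system for $\vu$. Its leading coefficients are H\"older continuous, and its first order coefficients and source lie in $L^sL^q$. For functions in $W^{1,s}L^q\cap L^sW^{2,q}$ the gradient is H\"older continuous, and in particular bounded. The $L^sL^q$ norm of the first order coefficients is small on short intervals, so these terms can be absorbed in (P1) on each of finitely many subintervals. Hence $\vu$ and $\nabla\vu$ are H\"older continuous up to $T_*$. Applying (P3), first to $\vr$ and then to $\vu$, we bound both in $C^{2+\epsilon}$. This contradicts maximality.
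\end{proof}

\subsection{Total mass, energy and moment estimates}
The following identities are obtained from \eqref{flow} by integration by parts. As $X_t$ preserves volume, we may write them in the original variable. The total mass $\bar\vr=\int\vr\dx$ is constant, and
\begin{equation}\label{energy}
\frac{\dd}{\dd t}\cE(\vr,\vm)+\int_{\mt}\big(\mu|\nabla\vu|^2+(\mu+\lambda)|\Div\vu|^2\big)\dx+\kappa_M\int_{\mt}\big(\vr|\nabla\vu|^2+P''(\vr)|\nabla\vr|^2\big)\dx=0 .
\end{equation}
The first integral equals $\int\mathbb S(\nabla\vu):\nabla\vu\dx$. Thus \eqref{ene} holds on $[0,T_*)$, and
\begin{equation}\label{enb}
\int_{\mt}\big(\vr|\vu|^2+\vr^\gamma+\vr\log(1+\vr)\big)\dx\le C .
\end{equation}
Similarly, for convex $\Phi\in C^2(\R^N)$,
\begin{equation}\label{Phi}
\frac{\dd}{\dd t}\int_{\mt}\vr\,\Phi(\vu)\dx\le\int_{\mt}\Phi'(\vu)\cdot\big(\cL\vu-\nabla p(\vr)\big)\dx .
\end{equation}
The term omitted here is $-\kappa_M\sum_j\int\vr\,\Phi''(\vu)\partial_j\vu\cdot\partial_j\vu\dx\le0$.

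Let $r=3q$ if $N=3$. If $N=2$, fix a finite $r\ge3q$ with $2/q+2/r<1$. In both cases
\begin{equation}\label{rq}
\frac2q+\frac Nr<1,\qquad H^1(\mt)\subset L^{2r/q}(\mt).
\end{equation}

\begin{Lemma}\label{L:mom}
There are $q_1\in(N,q]$ and $c\in(0,1)$, depending only on $N,q,\gamma$, with the following property. If $R\ge1$, $t_0\le T\wedge T_*$ and $\vr\le R$ on $[0,t_0)\times\mt$, then
\begin{gather}
\sup_{t<t_0}\|\vm\|_{L^{q_1}}\le CR^{1-c},\label{sublin}\\
\sup_{t<t_0}\|\vm\|_{L^q}+\|\vu\|_{L^q(0,t_0;L^r)}\le C(R).\label{serrin}
\end{gather}
The constants are deterministic.
\end{Lemma}

\begin{proof}
Take $\Phi(\vu)=|\vu|^q/q$ in \eqref{Phi} and set $J=\int\vr|\vu|^q\dx$. Integration by parts and Young's inequality give
\begin{align*}
-\int_{\mt}|\vu|^{q-2}\vu\cdot\cL\vu\dx
&\ge\int_{\mt}|\vu|^{q-2}\Big(\mu|\nabla\vu|^2+\mu(q-2)\big|\nabla|\vu|\big|^2\Big)\dx\\
&\quad+(\mu+\lambda)\int_{\mt}|\vu|^{q-2}\Big(|\Div\vu|^2-(q-2)|\Div\vu|\big|\nabla|\vu|\big|\Big)\dx\\
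&\ge\int_{\mt}|\vu|^{q-2}\Big(\mu|\nabla\vu|^2+\Big[\mu(q-2)-\frac{(\mu+\lambda)(q-2)^2}4\Big]\big|\nabla|\vu|\big|^2\Big)\dx .
\end{align*}
By \eqref{hyp} and $|\nabla|\vu||\le|\nabla\vu|$, this dominates a positive multiple of $\int|\vu|^{q-2}|\nabla\vu|^2\dx$. The pressure term in \eqref{Phi} is at most $C\int p(\vr)|\vu|^{q-2}|\nabla\vu|\dx$. Writing $g=|\vu|^{q/2}$, we obtain for some $c_0>0$
\[
J'+c_0\|\nabla g\|_{L^2}^2\le C\int_{\mt}\vr^{2\gamma}|\vu|^{q-2}\dx .
\]
With $b=1+q(\gamma-1)/2$ we have
\[
\vr^{2\gamma}|\vu|^{q-2}=\vr^b\,(\vr|\vu|^2)^{(q-2)/2}\,(\vr^\gamma)^{(4-q)/2}.
\]
Since $2<q\le4$, H\"older's inequality and \eqref{enb} bound the right-hand side above by $CR^b$.

Next we replace $\|\nabla g\|_{L^2}$ by a norm of $\vu$. Let $A=\{x:\vr(t,x)\ge\bar\vr/2\}$. For every $K>0$, \eqref{enb} gives
\[
\bar\vr\le\frac{\bar\vr}2+K|A|+\frac C{\log(1+K)} .
\]
As $\bar\vr\ge1/\Lambda_0$, it follows that $|A|\ge1/C$. Moreover $\int_Ag\dx\le C\int\vr(1+|\vu|^2)\dx\le C$, because $q\le4$. By \eqref{rq} and the Poincar\'e inequality,
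\[
\|\vu\|_{L^r}^q=\|g\|_{L^{2r/q}}^2\le C\big(1+\|\nabla g\|_{L^2}^2\big).
\]
Therefore, for some $c_1>0$,
\begin{equation}\label{ode}
J'+c_1\|\vu\|_{L^r}^q\le CR^b .
\end{equation}
Since $J(0)\le C$ and $\|\vm\|_{L^q}^q\le R^{q-1}J$, integration proves \eqref{serrin}.

To prove \eqref{sublin} we interpolate with the kinetic energy:
\[
J\le\Big(\int_{\mt}\vr|\vu|^2\dx\Big)^{\frac{2q}{3q-2}}\Big(\int_{\mt}\vr|\vu|^{3q}\dx\Big)^{\frac{q-2}{3q-2}}\le C\big(R\|\vu\|_{L^r}^{3q}\big)^{\frac{q-2}{3q-2}} .
\]
At any time at which $J'\ge0$, \eqref{ode} gives $\|\vu\|_{L^r}^q\le CR^b$. Consequently
\[
\sup_{t<t_0}J\le CR^{(q-2)\frac{1+3b}{3q-2}} .
\]
Interpolating once more with the kinetic energy, we find for $2<q_1\le q$
\[
\int_{\mt}|\vm|^{q_1}\dx\le R^{q_1-1}\int_{\mt}\vr|\vu|^{q_1}\dx\le CR^{q_1-1+\epsilon_1},\qquad\epsilon_1=(q_1-2)\frac{1+3b}{3q-2}.
\]
If $N=2$, then $\epsilon_1<1$ for $q_1$ close to $2$. If $N=3$, then $\gamma<3-4/q$ is equivalent to $1+3b<3q-2$, so $\epsilon_1<1$ for $q_1$ close to $3$. This gives \eqref{sublin} with $c=(1-\epsilon_1)/q_1$.
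\end{proof}

\subsection{Bounds for the density}

\begin{proof}[Proof of Proposition \ref{P:smooth}]
By \eqref{rq} we can fix $s\in(2,q)$ with $2/s+N/r<1$. Put $\beta=2(1/s-1/q)^{-1}$ and
\[
\alpha_0=\min\big\{\alpha_1,\ \alpha_2(N,\infty,q_1,1),\ \alpha_2(N,s,r,\beta)\big\}.
\]

\emph{The upper bound.} For $R\ge2\Lambda_0$ define
\[
\tau_R=T\wedge T_*\wedge\inf\{t<T_*:\|\vr(t)\|_{L^\infty}\ge R\}.
\]
Let $V$ solve \eqref{V} with $V(0)=0$ and $\bG=\vm\one_{[0,\tau_R)}$. On $[0,\tau_R)$, the difference $\vr-V$ solves \eqref{V} with zero source and initial value $\vr_0$. Hence $\vr\le\Lambda_0+V$ there. By \eqref{sublin}, $\|\bG\|_{L^\infty L^{q_1}}\le CR^{1-c}$ almost surely. Proposition \ref{P:max} gives $\E\|V\|_{L^\infty}\le CR^{1-c}$, and so
\begin{equation}\label{upper}
\PP(\tau_R<T\wedge T_*)\le\PP\big(\|V\|_{L^\infty}\ge R/2\big)\le CR^{-c}.
\end{equation}

\emph{The lower bound.} Here we use that the continuity equation is linear in $\vr$ once $\vu$ is given. Fix $R$ and an integer $L\ge1$, and let $t_j=jT/L$. If $t_j<\tau_R$, let $\phi_j$ be the classical solution of
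\[
\dd\phi_j+\Div(\phi_j\vu)\dt=\kappa\Delta\phi_j\dt+\sum_{|l_k|\le M}\bQ_k\cdot\nabla\phi_j\,\dd W_k,\qquad\phi_j(t_j)=1,
\]
on $I_j=[t_j,t_{j+1}\wedge\tau_R)$. In the variable $y$ this is a linear parabolic equation with regular coefficients. The comparison principle gives
\begin{equation}\label{comp}
\vr(t)\ge\phi_j(t)\min_{\mt}\vr(t_j),\qquad t\in I_j .
\end{equation}
Let $F_j$ be the event that $t_j<\tau_R$ and $\|\phi_j(t)-1\|_{L^\infty}=1/2$ for some $t\in I_j$. On $F_j$ let $\zeta_j$ be the first such time. Otherwise put $\zeta_j=t_{j+1}\wedge\tau_R$. By \eqref{serrin} and H\"older's inequality in time, the progressively measurable field $\bG_j=\phi_j\vu\one_{[t_j,\zeta_j)}$ satisfies
\[
\|\bG_j\|_{L^sL^r}\le C(R)L^{-(1/s-1/q)}=C(R)L^{-2/\beta}.
\]
The solution of \eqref{V} with source $\bG_j$ and zero initial value vanishes up to $t_j$ and equals $\phi_j-1$ on $[t_j,\zeta_j)$. Proposition \ref{P:max} and Chebyshev's inequality give $\PP(F_j)\le C(R)L^{-2}$. If none of $F_0,\dots,F_{L-1}$ occurs, we may iterate \eqref{comp}. Thus
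\begin{equation}\label{lower}
\PP\big(\vr\ge2^{-L}\Lambda_0^{-1}\ \text{on }[0,\tau_R)\times\mt\big)\ge1-C(R)L^{-1}.
\end{equation}

\emph{Conclusion.} Given $\varepsilon>0$, choose $R$ and then $L$ so that $CR^{-c}+C(R)L^{-1}\le\varepsilon$. By \eqref{serrin}, \eqref{upper} and \eqref{lower}, with probability at least $1-\varepsilon$ we have
\[
\sup_{t<T\wedge T_*}\NN(\vr(t),\vm(t))\le R+2^L\Lambda_0+C(R).
\]
On this event $T_*>T$ by Lemma \ref{L:local}. Since $\varepsilon$ and $T$ are arbitrary, $T_*=\infty$ almost surely. The numbers $R$ and $L$ do not depend on $n$, which proves \eqref{tight}.
\end{proof}

\section{Rough noise}\label{s:rough}

\subsection{Stability}
A single estimate gives uniqueness, continuous dependence and the convergence of the approximate solutions. The viscosity controls the difference of the momenta, and the noise controls the difference of the densities.

\begin{Proposition}\label{P:stab}
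Let $1\le M\le M'\le\infty$. Let $(\vr,\vm)$ and $(\vr',\vm')$ be solutions of \eqref{EM} with cut-offs $M$ and $M'$, and put $\delta\vr=\vr'-\vr$, $\delta\vm=\vm'-\vm$. Let $\Lambda$ be at least the value of $\NN$ at both initial data, and define
\[
\tau=T\wedge\inf\big\{t:\ \max\{\NN(\vr(t),\vm(t)),\NN(\vr'(t),\vm'(t))\}>\Lambda\big\}.
\]
Then
\begin{equation}\label{reg}
\E\int_0^\tau\|\vr'\|_{H^{1-2\sigma_0}}^2\dt\le C(\Lambda)
\end{equation}
and
\begin{equation}\label{stab}
\E\int_0^\tau\big(\|\delta\vr\|_{L^2}^2+\|\delta\vm\|_{L^2}^2\big)\dt\le C(\Lambda)\,\mathcal I,\qquad
\mathcal I=\|\delta\vr(0)\|_{H^{-2\sigma_0}}^2+\|\delta\vm(0)\|_{H^{-1}}^2+\kappa_M .
\end{equation}
\end{Proposition}

\begin{proof}
The paths are continuous in $H^{-1}$ and the sublevel sets of $\NN$ are closed in that space, so $\tau$ is a stopping time. In this proof the constants depend on $\Lambda$.

\emph{The density.} Proposition \ref{P:neg}, with $\sigma=\sigma_0$, $Y=\vr'$, $\bG=\vm'$ and equal cut-offs, gives \eqref{reg}, because $\alpha\le\sigma_0$. Now set $\sigma=2\sigma_0$ and apply the same proposition with $Y=\delta\vr$, $Y'=\vr'$ and $\bG=\delta\vm$. In view of \eqref{reg},
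\begin{equation}\label{d1}
\E\|\delta\vr(t\wedge\tau)\|_{H^{-\sigma}}^2+\E\int_0^{t\wedge\tau}\|\delta\vr\|_{H^{1-\alpha-\sigma}}^2\ds\le C\mathcal I+C\,\E\int_0^{t\wedge\tau}\|\delta\vm\|_{L^2}^2\ds .
\end{equation}
The right-hand side is finite. By \eqref{sigma0},
\begin{equation}\label{gap}
1-\alpha-\sigma\ge1-3\sigma_0>N/q .
\end{equation}

\emph{The momentum.} The process $Y=\delta\vm$ solves \eqref{lin} with $Y'=\vm'$ and $f=\cL\delta\vu-\Div\mathbb H$, where
\[
\delta\vu=\vu'-\vu=\frac{\delta\vm-\vu\,\delta\vr}{\vr'},\qquad
\mathbb H=\delta\vm\otimes\vu'+\vm\otimes\delta\vu+\big(p(\vr')-p(\vr)\big)\mathbb I .
\]
The embedding $H^{N/q}\subset L^{2q/(q-2)}$ gives $\|\vu\,\delta\vr\|_{L^2}\le C\|\delta\vr\|_{H^{N/q}}$. Its dual is $L^{2q/(q+2)}\subset H^{-N/q}$. Hence, for $t<\tau$,
\begin{gather}
\|\delta\vu\|_{L^2}+\|\mathbb H\|_{H^{-N/q}}\le C\big(\|\delta\vm\|_{L^2}+\|\delta\vr\|_{H^{N/q}}\big),\label{d2}\\
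\int_{\mt}\delta\vu\cdot\delta\vm\dx\ge\frac1{2\Lambda}\|\delta\vm\|_{L^2}^2-C\|\delta\vr\|_{H^{N/q}}^2 .\label{d3}
\end{gather}
In particular, the integrability required in \eqref{lin} holds. We apply Lemma \ref{L:balance} with the weight of Lemma \ref{L:weights}(b), which is the symbol of $(-\cL)^{-1}$. The mean of $\delta\vm$ is constant in time, and $|\widehat{\delta\vm}(0)|^2+\sum_\xi w[\widehat{\delta\vm}]$ is equivalent to $\|\delta\vm\|_{H^{-1}}^2$. The terms in the lemma are estimated as follows.
\begin{itemize}
\item The viscous part of $f$ contributes
\[
-2\int_{\mt}\delta\vu\cdot\delta\vm\dx+2\,\widehat{\delta\vu}(0)\cdot\widehat{\delta\vm}(0)\le-2\int_{\mt}\delta\vu\cdot\delta\vm\dx+2\|\delta\vu\|_{L^2}\|\delta\vm\|_{H^{-1}} .
\]
\item The flux $\mathbb H$ contributes at most $C\|\mathbb H\|_{H^{-N/q}}\|\delta\vm\|_{H^{N/q-1}}$.
\item The term with $\cA w$ is at most $C\|\delta\vm\|_{H^{-\alpha}}^2$.
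\item The term with $\mathcal Bw$ is at most $C\kappa_M\|\vm'\|_{L^2}^2\le C\kappa_M$, by \eqref{Gamma}.
\end{itemize}
The indices $-\alpha$ and $N/q-1$ lie in $(-1,0)$. The squares of the corresponding norms are therefore at most $\varepsilon\|\delta\vm\|_{L^2}^2+C_\varepsilon\|\delta\vm\|_{H^{-1}}^2$ for any $\varepsilon>0$. Using \eqref{d2}, \eqref{d3} and Young's inequality we arrive at
\begin{equation}\label{d4}
\E\|\delta\vm(t\wedge\tau)\|_{H^{-1}}^2+\E\int_0^{t\wedge\tau}\|\delta\vm\|_{L^2}^2\ds\le C\mathcal I+C\,\E\int_0^{t\wedge\tau}\big(\|\delta\vr\|_{H^{N/q}}^2+\|\delta\vm\|_{H^{-1}}^2\big)\ds .
\end{equation}

\emph{Conclusion.} Add a large multiple of \eqref{d4} to \eqref{d1}, so that the last term of \eqref{d1} is absorbed. By \eqref{gap},
\[
\|\delta\vr\|_{H^{N/q}}^2\le\varepsilon\|\delta\vr\|_{H^{1-\alpha-\sigma}}^2+C_\varepsilon\|\delta\vr\|_{H^{-\sigma}}^2 ,
\]
and for small $\varepsilon$ the first term is absorbed as well. Gronwall's lemma, applied to
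\[
t\mapsto\E\big(\|\delta\vr(t\wedge\tau)\|_{H^{-\sigma}}^2+\|\delta\vm(t\wedge\tau)\|_{H^{-1}}^2\big),
\]
now gives \eqref{stab}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\alpha_0$ be as in Proposition \ref{P:smooth}.

\emph{Uniqueness.} For two solutions with the same data we apply Proposition \ref{P:stab} with $M=M'=\infty$, so that $\mathcal I=0$. The solutions agree almost everywhere on $(0,\tau)\times\mt$, and almost surely $\tau=T$ for $\Lambda$ large enough. By weak continuity they are indistinguishable.

\emph{Existence.} Write $U=(\vr,\vm)$. Let $U_0^n$ be the convolution of $U_0$ with a nonnegative smooth approximate identity. Then $U_0^n\to U_0$ in $L^2$, $\NN(U_0^n)\le\NN(U_0)$ and, by convexity, $\cE(U_0^n)\le\cE(U_0)$. Let $U^n$ be the solution given by Proposition \ref{P:smooth} with $M=2^n$ and data $U_0^n$. Put $\Lambda_n=\sup_{t\le T}\NN(U^n(t))$. For $n\le n'$, $\varepsilon>0$ and $\Lambda\ge\NN(U_0)$, the estimates \eqref{tight} and \eqref{stab} give
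\[
\PP\big(\|U^n-U^{n'}\|_{L^2L^2}>\varepsilon\big)\le2\pi(\Lambda)+\varepsilon^{-2}C(\Lambda)\big(\|U_0^n-U_0^{n'}\|_{L^2}^2+\kappa_{2^n}\big).
\]
Letting $n\to\infty$ and then $\Lambda\to\infty$, we see that $U^n$ converges in probability in $L^2((0,T)\times\mt)$, for every $T$, to a progressively measurable limit $U$.

Pass to a subsequence which converges almost surely, and let $\Lambda_\infty=\liminf_n\Lambda_n$. Fatou's lemma and lower semicontinuity give
\begin{equation}\label{limit}
\PP(\Lambda_\infty>\Lambda)\le\pi(\Lambda),\qquad\NN(U(t))\le\Lambda_\infty\quad\text{for a.e. }t\le T .
\end{equation}
On the event $\{\Lambda_n\le\Lambda,\ \Lambda_\infty\le\Lambda\}$ we have, for a.e. $t\le T$,
\[
\|\vu^n-\vu\|_{L^2}\le C(\Lambda)\big(\|\vm^n-\vm\|_{L^2}+\|\vr^n-\vr\|_{L^2}^{1-2/q}\big).
\]
Hence $\vu^n\to\vu$ in $L^2L^2$, while $\vm^n\otimes\vu^n\to\vm\otimes\vu$ and $p(\vr^n)\to p(\vr)$ in $L^1L^1$, all in probability. For a fixed test function, the difference between the stochastic integrals for $U^n$ and for $U$ has quadratic variation at most
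\[
C\big(\|U^n-U\|_{L^2L^2}^2+\kappa_{2^n}\|U\|_{L^2L^2}^2\big).
\]
So the stochastic integrals converge in probability, uniformly on $[0,T]$.

It follows that $U$ satisfies the two identities of Definition \ref{D:sol} with $M=\infty$ for almost every $(\omega,t)$. Their right-hand sides provide continuous adapted versions of all Fourier coefficients of $U$. By \eqref{limit}, these define a version of $U$ which is weakly continuous in $L^2$ and satisfies $\NN(U(t))\le\Lambda_\infty$ for all $t\le T$. This proves (a).

\emph{Proof of} (b). For almost every $\omega$, choose a further subsequence along which $\Lambda_n$ is bounded. By \eqref{energy}, along it $\vu^n$ converges weakly to $\vu$ in $L^2(0,T;H^1)$. The energy and the dissipation are weakly lower semicontinuous. So \eqref{ene} holds for almost every final time, and then for every final time by the weak continuity of $U$. The regularity of $\vr$ follows from \eqref{reg} with $\Lambda\to\infty$, since $1-2\sigma_0\ge3/4$.

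\emph{Proof of} (c). By \eqref{limit}, the bound \eqref{tight} holds for the solutions of \eqref{p1}--\eqref{p2}, uniformly for data bounded with respect to $\NN$. Weak convergence in $L^2$ implies strong convergence in $H^{-2\sigma_0}$ and in $H^{-1}$. The claim follows from \eqref{stab} with $M=M'=\infty$, by the same argument as for the sequence $U^n$. \qed

\begin{thebibliography}{99}

\bibitem{Ag} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{AV} S. Armstrong, V. Vicol, Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11 (2025).

\bibitem{BGM} M. Bagnara, L. Galeati, M. Maurelli, Regularization by rough Kraichnan noise for the generalised SQG equations. arXiv:2405.12181.

\bibitem{BFHM} D. Breit, E. Feireisl, M. Hofmanov\'a, P. B. Mucha, Compressible fluids excited by space-dependent transport noise. arXiv:2504.10256.

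\bibitem{BFHZ} D. Breit, E. Feireisl, M. Hofmanov\'a, E. Zatorska, Compressible Navier--Stokes system with transport noise. arXiv:2112.05743.

\bibitem{Bz} H. Br\'ezis, Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations. In: \emph{Contributions to Nonlinear Functional Analysis}, Academic Press, 1971, 101--156.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids. arXiv:2208.09445.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\mathbb R^3$. arXiv:2310.05325.

\bibitem{CM} M. Coghi, M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. arXiv:2308.03216.

\bibitem{DK} H. Dong, D. Kim, On $L_p$-estimates for elliptic and parabolic equations with $A_p$ weights. \emph{Trans. Amer. Math. Soc.} 370 (2018), 5081--5130.

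\bibitem{DGP} T. D. Drivas, L. Galeati, U. Pappalettera, Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.

\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

\bibitem{FV} E. Feireisl, A. Vasseur, New perspectives in fluid dynamics: mathematical analysis of a model proposed by Howard Brenner. In: \emph{New Directions in Mathematical Fluid Mechanics}, Birkh\"auser, 2010, 153--179.

\bibitem{FL} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180 (2021), 309--363.

\bibitem{Ga} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020), 833--868.

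\bibitem{GGM} L. Galeati, F. Grotto, M. Maurelli, Anomalous regularization in Kraichnan's passive scalar model. arXiv:2407.16668.

\bibitem{Ho} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data. \emph{J. Differential Equations} 120 (1995), 215--254.

\bibitem{HMZ} X. Huang, W. Meng, X. Zhang, Global regularity of the multi-dimensional compressible Navier--Stokes--Korteweg system with large initial data. arXiv:2602.00455.

\bibitem{KS} D. Kinderlehrer, G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}. Academic Press, 1980.

\bibitem{Kr} R. H. Kraichnan, Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11 (1968), 945--953.

\bibitem{Kry} N. V. Krylov, A relatively short proof of It\^o's formula for SPDEs and its applications. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013), 152--174.

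\bibitem{KR} N. V. Krylov, B. L. Rozovskii, Stochastic evolution equations. \emph{J. Soviet Math.} 16 (1981), 1233--1277.

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}. Oxford University Press, 1998.

\bibitem{LT} D. Luo, B. Tang, Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus. arXiv:2611.12003.

\bibitem{LTZ} D. Luo, B. Tang, G. Zhao, An elementary approach to mixing and dissipation enhancement by transport noise. arXiv:2402.07484.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid II: singularity formation. \emph{Ann. of Math.} 196 (2022), 779--889.

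\bibitem{Ro} K. Rowan, The Obukhov--Corrsin spectrum of passive scalar turbulence through anomalous regularization. Preprint, 2025.

\bibitem{SWZ} Y. Sun, C. Wang, Z. Zhang, A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations. \emph{J. Math. Pures Appl.} 95 (2011), 36--47.

\end{thebibliography}

\end{document}
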